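# Symmetric differentials and the sharp degree for ample cotangent bundles of complete intersections in $\mathbb P^N$

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper determines, asymptotically and with the exact constant, the degrees in which a general complete intersection in $\mathbb P^N$ of dimension close to $N/2$ has ample cotangent bundle. The threshold is given by the first zero of a Bessel function. The same method locates, in each fixed dimension, the twist at which the symmetric differentials of a general complete intersection of dimension $N/2$ and large degree disappear.

The motivation is the behaviour of $H^0(X,S^m\Omega^1_X(k))$ for a smooth $X^n\subset\mathbb P^N$. Schneider [Sc92] proved that this space vanishes if $n>N/2$ and $k<m$. Bogomolov and De Oliveira [BO08] explained this vanishing through the fibers of the tangent map and studied the boundary case $k=m$. For $n\le N/2$ the obstruction is absent, and one wants to know how far below $\Omega^1_X(1)$ positivity persists. Debarre [De05] conjectured that $\Omega^1_X$ itself is ample when $X$ is a general complete intersection of large degrees with $n\le N/2$.

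The conjecture was proved by Xie [Xi18], for degrees at least $N^{N^2}$, and by Brotbek and Darondeau [BD18]. Deng [Den16] lowered the bound to $16c^2(2N)^{2N+2c}$, where $c$ is the codimension. Brotbek [Br14] had earlier treated surfaces, and proved ampleness outside a set of codimension two in every dimension. Coskun and Riedl [CR20] obtained a quadratic bound for this weaker property. They also obtained polynomial bounds for ampleness when $c\ge 2n-2$. In the range $n\le c<2n-2$, the published bounds known to us are superexponential.

Let $j_a$ be the first positive zero of the Bessel function $J_a$. Fix $a=c-n\ge0$, let $N$ be large, and suppose the degrees are at least $\varepsilon N^2$. Theorem B says that, up to an arbitrarily small error in the constant,

$$\Omega^1_X\text{ is ample for general }X\quad\Longleftrightarrow\quad N\sum_{k=1}^c\frac1{d_k}<\frac{j_a^2}{4}.$$

On the other side of the threshold no smooth complete intersection has nef cotangent bundle. There is a similar criterion for each twist $\Omega^1_X(1-t)$ with $t>0$. It follows (Theorem C) that the optimal degree bound in Debarre's conjecture is asymptotic to

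$$\frac{2N^2}{j_0^2}\approx0.3458\,N^2\quad(N\text{ even}),\qquad \frac{2N^2}{j_1^2}\approx0.1362\,N^2\quad(N\text{ odd}).$$

Theorem D concerns general complete intersections of type $(d,\dots,d)$ in $\mathbb P^{2n}$, with $n$ fixed and $d$ large. It gives an explicit algebraic number $u_n$ such that $\Omega^1_X(-t)$ is ample for $t\le(u_n-\varepsilon)d$. For $t\ge (u_n+\varepsilon)d$, no symmetric power of this bundle has a section.

We use no special complete intersection with ample cotangent bundle. Instead we bound the vanishing order of one symmetric differential in two ways.

The lower bound comes from differentiating in the coefficients of the equations. This is the variational method of Clemens, Ein, Voisin [Vo96] and Siu [Si04], applied to base loci in the spirit of [EKL95]. The new point is that the cost of a derivative can be made arbitrarily small, which we prove in characteristic $p$. This is what produces the exact constant.

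The upper bound comes from a family of complete intersections through a fixed curve. The dimension count that makes this family meet the base locus is related to the Grassmannian technique of Riedl and Yang [RY22]. The differential itself is produced by a relative version of the algebraic Morse inequality. Very unequal degrees are handled by Xie's device of factoring the equations [Xi18].

The results are asymptotic. We do not find the exact least degree for a given $N$, and in the range $c\ge 2n-2$ the bounds of [CR20] are better than ours.

## 1. Twisted symmetric differentials in families of complete intersections

### 1.1 Preliminaries

We work over $\mathbb C$, except in the proof of Lemma 1.1. We write $\mathbb P(E)$ for the bundle of rank one quotients, and use rational twists as in [La04, §6.2]. Ampleness is an open condition on the fibers of a proper morphism, flat or not [EGA III, 4.7.1].

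Let $R_e$ be the space of forms of degree $e$ on $\mathbb P^N$. Let $M_e\subset R_e\otimes\mathcal O$ be the bundle whose fiber at $x$ consists of the forms vanishing at $x$. The bundle $M_e(1)$ is globally generated, and $M_{e+1}$ is a quotient of $M_e\otimes R_1$.

Let $\mathrm{Fl}=\mathbb P(\Omega^1_{\mathbb P^N}(1))$ be the variety of pairs $(x,\ell)$, where $\ell$ is a line through $x$. Let $\zeta$ be its tautological class and $H$ the hyperplane class. Then

$$L_t=\zeta-tH$$

is the tautological class of $\Omega^1(1-t)$. The class $L_{-1}$ is the pullback of the Plücker class, and $A=L_{-2}$ is ample. With brackets denoting coefficients, the Euler sequence gives

$$\int_{\mathrm{Fl}}f(\zeta,H)=[\zeta^{N-1}H^N]f-[\zeta^NH^{N-1}]f.\tag{1.1.1}$$

A *system* consists of degrees $d_1,\dots,d_r$ and an integer $c\le r$. Let $S$ be the product of the projective spaces of forms of these degrees. For $F\in S$ put

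$$X_F=\{F_1=\dots=F_r=0\},\qquad Y_F=\{F_1=\dots=F_c=0\},$$

$$\mathcal P_F=\{(x,\ell): x\in X_F,\ dF_k(x)|_\ell=0\text{ for }k\le c\}.$$

For general $F$ we have $\mathcal P_F=\mathbb P(\Omega^1_{Y_F}|_{X_F})$. The case of interest is $r=c$; the other systems appear when equations are factored. Put

$$a=r+c-N,\quad n=N-r,\quad d=\min d_k,\quad d^+=\max d_k,\quad \alpha_k=\frac1{d_k-1},\quad\alpha=\frac1{d-1}.$$

Throughout Section 1 we assume $a\ge0$, $n\ge1$, $N-c\ge2$ and $d\ge N+2$. Note that $c=a+n$.

The $\mathcal P_F$ are the fibers of a smooth irreducible variety $\mathcal P\subset \mathrm{Fl}\times S$. Over $\mathrm{Fl}$, it is the product of the bundles of lines in the subbundles $\mathcal M_k\subset R_{d_k}\otimes\mathcal O$ defined by the conditions on $F_k$. Define

$$t_0=\sup\{t\in\mathbb Q: L_t\text{ is ample on some }\mathcal P_F\}\in[-1,\infty).$$

Openness of ampleness and convex combinations with $A$ give two facts for rational $t$.

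- If $t<t_0$, then $L_t$ is ample on the general $\mathcal P_F$.
- If $t>t_0$, then *every* $\mathcal P_F$ contains a curve $C$ with $L_t\cdot C<0$. Such a curve has $H\cdot C>0$, since $\zeta$ is ample on the fibers of $\mathrm{Fl}\to\mathbb P^N$.

Let $\sigma_l$ be the $l$-th elementary symmetric function of $\alpha_1,\dots,\alpha_c$. For a real number $\rho$ put

$$\Theta(\rho)=(H+\rho)^r\prod_{k\le c}(H+\rho+\alpha_k\zeta)=\sum_l\sigma_l\,\zeta^l(H+\rho)^{N+a-l}.$$

The class of the general $\mathcal P_F$ is a positive multiple of $\Theta(0)$. We shall use the polynomials

$$P(t)=\frac{(N-1-a)!}{\sigma_a}\int_{\mathrm{Fl}}\exp(L_t)\,\Theta(0),\qquad Q(\rho)=\frac{(N-1-a)!}{\sigma_a}\int_{\mathrm{Fl}}\exp(A)\,H\,\Theta(\rho).$$

Let $\Lambda>0$ be the constant for which $\int_{\mathcal P_F}\exp(L_t)=\Lambda P(t)$.

### 1.2 Forms vanishing at a point

We say that a system satisfies $(\mathrm H_\eta)$, where $\eta>0$, if

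$$M_{\lfloor d/2\rfloor}(\eta)\text{ is nef on }X_F\text{ for all }F\text{ in a dense open subset of }S.$$

Every system satisfies $(\mathrm H_1)$. The next lemma allows $\eta$ to be small.

**Lemma 1.1.** *Let $p$ be a prime and $k_p=(p^5-1)/(p-1)$. Suppose that $r\ge N/2$, $d\ge k_p^2$ and $e\ge(N+1)k_p$. Then $M_e(2/(p-1))$ is ample on the general $X_F$.*

*Proof.* By openness of ampleness on the parameter scheme over $\mathbb Z$, it is enough to find one example over $\overline{\mathbb F}_p$. Write $x^{[i]}$ for the vector of $p^i$-th powers of the coordinates of $x$.

For $k\le r$ choose $q_k\in\{4,5\}$ and a general $q_k$-linear form $T_k$. Let $Z$ be the common zero set of the forms

$$f_k(x)=T_k(x,x^{[1]},\dots,x^{[q_k-1]}).$$

For $0\le i<q_k$ consider

$$T_k(x,\dots,x^{[i-1]},z,z^{[1]},\dots,z^{[q_k-1-i]})$$

as a polynomial in $z$ whose coefficients are forms in $x$. Raise each coefficient to the power $p^{4-i}$, and call the result $g_{k,i}(x;z)$. It has degree at most $k_p$ in $z$ and less than $p^4/(p-1)$ in $x$.

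We claim that, for every $x\in Z$, the forms $g_{k,i}(x;\cdot)$ cut out the reduced point $x^{[4]}$. The value of $g_{k,i}(x;\cdot)$ at $y^{[4]}$ is the $p^{4-i}$-th power of

$$T_k(x,\dots,x^{[i-1]},y^{[i]},y^{[i+1]},\dots,y^{[q_k-1]}).\tag{1.2.1}$$

Its derivative at $x^{[4]}$ in the direction $y^{[4]}$ is the $p^{4-i}$-th power of

$$T_k(x,\dots,x^{[i-1]},y^{[i]},x^{[i+1]},\dots,x^{[q_k-1]}).\tag{1.2.2}$$

Fix linearly independent $x$ and $y$. The vanishing of $f_k(x)$ and of all the expressions (1.2.1) imposes $q_k+1\ge5$ independent linear conditions on $T_k$. The same holds with (1.2.2) in place of (1.2.1). The pairs $([x],[y])$ form a variety of dimension $2N<5r$. So for general $T_k$ neither set of conditions holds for any pair, which proves the claim.

Forms of degree at most $k_p$ that cut out a reduced point generate its ideal in every degree $e\ge(N+1)k_p$. Indeed, their Koszul complex on $\mathbb P^N$ is exact away from the point. The usual chase [La04, Appendix B] then requires only the vanishing of $H^N$ of its $(N+1)$-st term twisted by $\mathcal O(e)$.

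Let $\phi(x)=x^{[4]}$. We have shown that $\phi^*M_e|_Z$ is a quotient of a sum of line bundles $\mathcal O(-u)$ with $u<p^4/(p-1)$. Hence $M_e(1/(p-1))$ is nef on $\phi(Z)$. The set $\phi(Z)$ is defined by the Frobenius conjugates of the $f_k$, which are again general forms of the same shape. So $M_e(1/(p-1))$ is nef on the general $Z$.

The two possible degrees of $f_k$ are $(p^4-1)/(p-1)$ and $k_p$, and they are coprime. Each $d_k$ is therefore a nonnegative integral combination of them. Take $F_k$ to be the corresponding product of powers of two general forms, one of each shape. Then $X_F$ is set-theoretically a finite union of sets $Z$ as above, and $M_e(2/(p-1))$ is ample on it. ∎

### 1.3 A lower bound for the order of vanishing

Assume $(\mathrm H_\eta)$. Fix $t\in\mathbb Q$ and $m\ge1$ with $mt\in\mathbb Z$. Choose a dense open $U\subset S$, invariant under $PGL_{N+1}$, over which:

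- $X_F$ and $Y_F$ are smooth of the expected dimensions;
- the nefness in $(\mathrm H_\eta)$ holds;
- $h^0(\mathcal P_F,mL_t)$ is constant.

The direct image of $mL_t$ is locally free on $U$ and commutes with base change. Let $\mathfrak b$ be the relative base ideal of $mL_t$ on $\mathcal P|_U$. It is invariant under $PGL_{N+1}$.

**Lemma 1.2.** *Let $t'$ be rational with $t_0<t'<t\le d-2$. For every $F\in U$ there is a curve $C\subset\mathcal P_F$ with $H\cdot C>0$ such that*

$$\operatorname{ord}_z\mathfrak b\ge\frac{m(t-t')}{2\eta}\qquad\text{for all }z\in C.$$

*Proof.* Take a curve $C$ with $L_{t'}\cdot C<0$. We first show that $\mathcal M_k(2\eta H)$ is nef on $C$. Put $e=\lfloor d/2\rfloor$.

For $k>c$ we have $\mathcal M_k=M_{d_k}$, and there is nothing to prove. For $k\le c$, taking the gradient at $x$ gives an exact sequence

$$M_e\otimes M_{d_k-e}\longrightarrow\mathcal M_k\longrightarrow \ell^\perp((d_k-1)H)\longrightarrow0,$$

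where $\ell^\perp$ is the bundle of linear forms vanishing on $\ell$. The first term, twisted by $2\eta H$, is nef by $(\mathrm H_\eta)$. The bundle $\ell^\perp(L_{-1})$ is globally generated, and

$$L_{-1}\cdot C<(t'+1)H\cdot C\le(d_k-1)H\cdot C.$$

So the last term is nef on $C$, and the assertion follows.

The relative tangent bundle $\mathcal T$ of $\mathcal P\to\mathrm{Fl}$, restricted to $C$, is a quotient of $\bigoplus\mathcal M_k$. Hence $\mathcal T(2\eta H)$ is nef on $C$.

We may assume $\mathfrak b\neq0$. Let $\mu$ be the least order of $\mathfrak b$ at a point of $C$, attained at $z$. The group acts transitively on $\mathrm{Fl}$, so in a suitable local trivialization of $\mathcal P\to\mathrm{Fl}$ the ideal $\mathfrak b$ is pulled back from the fiber. Thus there is a section $s$ of $mL_t$, defined over a neighbourhood of $F$ in $U$, whose restriction to the fiber of $\mathcal P\to\mathrm{Fl}$ through $z$ has order exactly $\mu$ at $z$.

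The section $s$ has order at least $\mu$ at every point of $C$. Its Taylor term of degree $\mu$ along the fibers therefore defines a nonzero homomorphism $S^\mu\mathcal T\to\mathcal O(mL_t)$ on $C$. Consequently

$$-2\eta\mu\,H\cdot C\le mL_t\cdot C<-m(t-t')\,H\cdot C.\qquad∎$$

### 1.4 Complete intersections through a curve

Choose integers $n_k\ge0$ with $\sum_{k\le r}n_k=n-1$. Choose very general subspaces $W_k\subset R_{d_k}$ of dimensions $n_k+1$. Together they define a smooth complete intersection curve $\Gamma\subset\mathbb P^N$.

Let $\Pi\subset S$ be the product of the corresponding projective spaces, with hyperplane classes $h_k$. Every $X_F$ with $F\in\Pi$ contains $\Gamma$ and is smooth along it, and so is every $Y_F$.

Let $\mathcal P_W$ be the restriction of $\mathcal P$ to $\Pi$, and let $\mathcal H_W\subset\mathcal P_W$ be the divisor $x_0=0$. Both universal varieties are smooth, irreducible and dominate $S$. Kleiman's transversality theorem [Kl74] then shows that $\mathcal P_W$ and $\mathcal H_W$ are smooth, and that all their components dominate $\Pi$. In particular $\mathcal P_W$ is irreducible.

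For rational $b>0$ put

$$D=b\sum n_kh_k,\qquad B(b)=2+Nb+\frac2d\Big(\frac{c\,d^+}{N-c}+N+2\Big).$$

We need two standard results.

1. The cotangent bundle of a smooth variety with ample canonical bundle is slope semistable with respect to that bundle, by the existence of a Kähler–Einstein metric [Ko87].
2. The generalized Grauert–Mülich theorem ([Fl84]; [HL10, Theorem 3.1.5]) concerns a semistable bundle restricted to a general complete intersection curve $\Gamma$. Consecutive Harder–Narasimhan slopes of the restriction differ by at most $\max\{0,-\mu_{\min}(\mathcal T'|_\Gamma)\}$. Here $\mathcal T'$ is the relative tangent bundle of the universal curve over the variety.

In our situation $\mathcal T'|_\Gamma$ is a quotient of a sum of bundles $M_e$, so the gaps are at most $\deg\Gamma$. For general $F\in\Pi$, the variety $Y_F$ has ample canonical bundle, and $\Gamma$ is a general complete intersection curve in it. We obtain

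$$\mu_{\max}(\Omega^1_{Y_F}|_\Gamma)\le\Big(\frac{c\,d^+}{N-c}+N\Big)\deg\Gamma.\tag{1.4.1}$$

**Lemma 1.3.** *Let $t\ge-1$, and let $s$ be a nonzero section of $m(L_t+D)$ on $\mathcal P_W$. For all but finitely many $x\in\Gamma$, the section $s$ has order at most $mB(b)$ at every point of $\mathcal P_W$ lying over $x$.*

*Proof.* Let $\mathcal X_W\subset\mathbb P^N\times\Pi$ be the family of the $X_F$. It is smooth near $\mathcal B=\Gamma\times\Pi$. There $\mathcal P_W=\mathbb P(\mathcal E)$, where $\mathcal E$ restricts to $\Omega^1_{Y_F}$ on each $X_F$. We regard $s$ as a section of

$$S^m\mathcal E\big(m(1-t)H+mD\big).$$

Let $\mathcal U_k=W_k/\mathcal O(-h_k)$ be the universal quotient bundle. The conormal bundle of $\mathcal B$ in $\mathcal X_W$ is $\mathcal C=\bigoplus\mathcal U_k(-d_kH)$. Let $\nu$ be the order of $s$ along $\mathcal B$. Its leading term is a nonzero section $s_\nu$ of

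$$S^\nu\mathcal C\otimes S^m\mathcal E\big(m(1-t)H+mD\big)\quad\text{on }\mathcal B.$$

Restricting to $\Gamma\times\{F\}$ for general $F$ and using (1.4.1) gives

$$\nu d\le m\Big(\frac{c\,d^+}{N-c}+N+2\Big).\tag{1.4.2}$$

For all but finitely many $x\in\Gamma$, the section $s_\nu$ is not identically zero on $\{x\}\times\Pi$. The differentials at $x$ embed $\bigoplus W_k$ in $\Omega^1_{\mathbb P^N,x}$. So on $\{x\}\times\Pi$ the bundle $\mathcal E$ is the direct sum of $\bigoplus_{k\le c}\mathcal U_k$ and a trivial bundle.

Given $F\in\Pi$, join it to a general point by a smooth rational curve that maps to a line in each factor of positive dimension. On this curve each $\mathcal U_k$ is a sum of line bundles of degrees $0$ and $1$. Hence $s_\nu$ is a section of a sum of line bundles of degrees at most $\nu+m+mNb$, and its order at $F$ is at most this number. (If $\Pi$ is a point, that order is zero.)

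It follows that the coefficients of $s$ have order at most $2\nu+m+mNb$ at $(x,F)$. Since $s$ is a polynomial of degree $m$ on the fibers of $\mathbb P(\mathcal E)$, its order at any point above $(x,F)$ exceeds this by at most $m$. The lemma follows from (1.4.2). ∎

We now produce sections slightly beyond the ample range, with controlled degree in the parameters.

**Lemma 1.4.** *Suppose that the rational numbers $t>t_0$ and $b>0$ satisfy*

$$P(t_0)>(t-t_0)\,Q(0)+(t+2)\big(Q(\alpha/b)-Q(0)\big).\tag{1.4.3}$$

*Then $m(L_t+D)$ has a nonzero section on $\mathcal P_W$ for all large and sufficiently divisible $m$.*

*Proof.* Choose a rational $t_1\in(-2,t_0)$ such that (1.4.3) still holds with $t_1$ in place of $t_0$. Let $\mathbb K=\mathbb C(\Pi)$, and let $\mathcal P_{\mathbb K}$ and $\mathcal H_{\mathbb K}$ be the generic fibers. The class $L_{t_1}$ is ample on $\mathcal P_{\mathbb K}$. Put

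$$\kappa_m=h^0(\Pi,mD)\sim\kappa\, m^{n-1},\qquad\kappa=\prod_k\frac{(bn_k)^{n_k}}{n_k!}.$$

For large $m$, the sections of $mA$ on $\mathrm{Fl}$ span $H^0(\mathcal P_{\mathbb K},mA)$ and $H^0(\mathcal H_{\mathbb K},mA)$ over $\mathbb K$. Multiplying a $\mathbb K$-basis of such sections by $H^0(\Pi,mD)$ gives

$$h^0(\mathcal P_W,mA+mD)\ge\kappa_m\,h^0(\mathcal P_{\mathbb K},mA).\tag{1.4.4}$$

Put $E_m=h^0(\mathcal H_W,mA+mD)-\kappa_m\,h^0(\mathcal H_{\mathbb K},mA)$. We claim that for every $j\ge0$,

$$h^0(\mathcal H_W,mA-jH+mD)\le\kappa_m\,h^0(\mathcal H_{\mathbb K},mA-jH)+E_m.\tag{1.4.5}$$

Multiplication by $x_1^j$ embeds the space on the left into $H^0(\mathcal H_W,mA+mD)$. Its image lies in the $\mathbb K$-subspace $x_1^jH^0(\mathcal H_{\mathbb K},mA-jH)$. Choose sections of $mA$ on $\mathrm{Fl}$ that form a $\mathbb K$-basis of a complement of this subspace. Their products with a basis of $H^0(\Pi,mD)$ are independent modulo the image. This proves (1.4.5).

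For large $m$, Kodaira vanishing applies to $mA-jH$ on $\mathcal P_{\mathbb K}$ for all $0\le j\le m(t_1+2)$. Therefore

$$\sum_{0\le j<m(t_1+2)}h^0(\mathcal H_{\mathbb K},mA-jH)=h^0(\mathcal P_{\mathbb K},mA)-h^0(\mathcal P_{\mathbb K},mL_{t_1}).$$

For larger $j$ we bound each term by $h^0(\mathcal H_{\mathbb K},mA)$. Now subtract the divisor $\mathcal H_W$ from $mA+mD$ a total of $m(t+2)$ times. From (1.4.4) and (1.4.5) we get

$$h^0(\mathcal P_W,mL_t+mD)\ge\kappa_m\Big(h^0(\mathcal P_{\mathbb K},mL_{t_1})-m(t-t_1)\,h^0(\mathcal H_{\mathbb K},mA)\Big)-m(t+2)E_m.\tag{1.4.6}$$

It remains to estimate $E_m$. The class of $\mathcal H_W$ in $\mathrm{Fl}\times\Pi$ is

$$H\prod_{k\le r}(d_kH+h_k)\prod_{k\le c}\big(\zeta+(d_k-1)H+h_k\big).$$

The classes $A$, $H$ and $\zeta+(d_k-1)H$ are nef. Moreover $\int_\Pi\exp(D)\prod h_k^{i_k}\le\kappa\, b^{-\sum i_k}$. So we may replace each $h_k$ by the number $1/b$ to obtain an upper bound. Since $1/d_k\le\alpha_k\le\alpha$, this gives

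$$\int_{\mathcal H_W}\exp(A+D)\le\kappa\Lambda\,Q(\alpha/b).$$

We also have $\int_{\mathcal H_{\mathbb K}}\exp(A)=\Lambda Q(0)$. Apply asymptotic Riemann–Roch to the ample classes in (1.4.6) and divide by $m^{\dim\mathcal P_W}$. The limit of the right side is at least

$$\kappa\Lambda\Big(P(t_1)-(t-t_1)Q(0)-(t+2)\big(Q(\alpha/b)-Q(0)\big)\Big),$$

which is positive. ∎

### 1.5 Comparison of the two bounds

**Theorem A.** *Consider a system satisfying $(\mathrm H_\eta)$. If the rational numbers $t\in(t_0,d-2]$ and $b>0$ satisfy (1.4.3), then*

$$t-t_0\le2\eta\,B(b).$$

*Proof.* Fix a rational $t'\in(t_0,t)$. For each admissible $m$, let $\Sigma_m\subset\mathbb P^N\times U$ be the image of the locus

$$\{z:\operatorname{ord}_z\mathfrak b\ge m(t-t')/2\eta\}.$$

This image is closed and invariant under $PGL_{N+1}$. By Lemma 1.2 it has dimension at least $\dim S+1$.

For $x\in\mathbb P^N$, let $S_x\subset S$ be the product of projective spaces defined by $F(x)=0$. It has codimension $r$ in $S$. By homogeneity, the fiber of $\Sigma_m$ over $x$ has codimension at most $N-r-1=n-1$ in $S_x$.

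Choose a locally closed subvariety of this fiber of codimension exactly $n-1$ in $S_x$. Its closure has a nonzero cohomology class. By Kleiman's theorem there is therefore a multi-index $(n_k)$, with $\sum n_k=n-1$, such that a general product of linear subspaces of dimensions $n_k$ in $S_x$ meets the fiber. By homogeneity the same multi-index works for all $x$.

The variety of pairs $(x,W)$ with $x\in\Gamma$ is irreducible. It follows that for general $W$ with this multi-index, $\{x\}\times\Pi$ meets $\Sigma_m$ for all but finitely many $x\in\Gamma$.

There are finitely many multi-indices and countably many $m$. For each multi-index, fix a very general $W$. Choose $m$ so that Lemma 1.4 gives a nonzero section for each of them. Let $s$ be the section for the multi-index associated with $\Sigma_m$.

For general $x\in\Gamma$ there is then a point $z\in\mathcal P_W$, lying over $x$ and over $U$, with $\operatorname{ord}_z\mathfrak b\ge m(t-t')/2\eta$. By base change, $s$ lies locally in $\mathfrak b\cdot\mathcal O_{\mathcal P_W}$. Lemma 1.3 gives

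$$\frac{m(t-t')}{2\eta}\le\operatorname{ord}_zs\le mB(b).$$

Let $t'$ tend to $t_0$. ∎

## 2. The threshold for ampleness

### 2.1 Large dimension

Put

$$\Phi_a(x)=\sum_{j\ge0}\frac{a!\,(-x)^j}{j!\,(a+j)!}=a!\,x^{-a/2}J_a(2\sqrt x).$$

This function is at least $1$ for $x\le0$ and is positive for $x<j_a^2/4$. It changes sign at $j_a^2/4$. For a system, put

$$\tau=N\sum_{k\le c}\alpha_k=N\sigma_1.$$

**Lemma 2.1.** *Fix $a\ge0$ and $\varepsilon>0$. Consider systems with this value of $a$, with $n\ge1$ and $d\ge\varepsilon N^2$. Let $N\to\infty$.*

1. *We have $P(t)-\Phi_a(\tau t)\to0$, uniformly over these systems and over bounded sets of $t$.*
2. *Suppose that $a=0$, or that $\tau\ge\tau_0$ for a fixed $\tau_0>0$. Then there is a constant $C_1$ such that, for large $N$ and all $\rho\ge0$,*

$$Q(0)\le C_1,\qquad Q(\rho)-Q(0)\le C_1\big((1+\rho)^{2N}-1\big).$$

*Proof.* The number $\tau$ is bounded, $N\alpha\to0$, and $c\le(N+a)/2$. For $0\le l\le c$ put

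$$w_l=\frac{\sigma_l\,(N-1-a)!}{\sigma_a\,(N-1-l)!},$$

and put $w_l=0$ for $l>c$. Thus $w_a=1$. Expanding the product $\sigma_1\sigma_l$ gives

$$(\sigma_1-l\alpha)\,\sigma_l\le(l+1)\,\sigma_{l+1}\le\sigma_1\sigma_l.$$

Hence $w_{a+j}\le a!\,\tau^j/(a+j)!$, and for fixed $j$ the difference of the two sides tends to zero. By (1.1.1),

$$P(t)=\sum_{j\ge0}w_{a+j}\frac{(-t)^j}{j!}-\sum_{j\ge1}w_{a+j}\frac{(-t)^{j-1}}{(j-1)!\,(N-a-j)}.\tag{2.1.1}$$

In the nonzero terms we have $N-a-j\ge(N-a)/2$. Dominated convergence proves part 1.

Under the hypothesis of part 2, the same inequalities bound the finitely many $w_l$ with $l<a$. So $\sum w_l$ is bounded. Since $2^i/i!\le2$ for all $i$, formula (1.1.1) gives

$$\int_{\mathrm{Fl}}\exp(A)\,\zeta^lH^i\le\frac2{(N-1-l)!}.$$

Expanding $\Theta(\rho)$ proves part 2, with $C_1$ any upper bound for $2\sum w_l$. ∎

**Theorem B.** *Fix an integer $a\ge0$, a rational number $t>0$ and $\varepsilon>0$. The following holds for all sufficiently large $N$ such that $c=(N+a)/2$ is an integer. Let $d_1,\dots,d_c\ge\varepsilon N^2$, and put $\tau=N\sum1/(d_k-1)$.*

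1. *If $t\tau\le j_a^2/4-\varepsilon$, then $\Omega^1_X(1-t)$ is ample for the general complete intersection $X\subset\mathbb P^N$ of these degrees.*
2. *If $t\tau\ge j_a^2/4+\varepsilon$, then $\Omega^1_X(1-t)$ is not nef for any smooth complete intersection $X$ of these degrees.*

Replacing $d_k-1$ by $d_k$ changes $\tau$ by $O(N^{-2})$. So the case $t=1$ is the criterion stated in the introduction.

*Proof.* We may assume $\varepsilon\le1/2$.

For part 2, fix $x\in(j_a^2/4,\,j_a^2/4+\varepsilon)$ with $\Phi_a(x)<0$. If $L_t$ is nef on $\mathbb P(\Omega^1_X)$, then so is $L_{x/\tau}$, because $x/\tau\le t$. Hence $P(x/\tau)\ge0$. This contradicts Lemma 2.1 for large $N$.

For part 1, fix an even integer $K\ge8t/\varepsilon$ with $K\ge2$. We first prove the following statement.

$(*)$ For large $N$, the class $L_t$ is ample on the general $\mathcal P_F$ for every system with

$$r+c=N+a,\qquad\varepsilon N^2\le d_k\le KN^2,\qquad t\tau\le j_a^2/4-\varepsilon/2.$$

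If $r\ge N$, the general $X_F$ is finite or empty, and $(*)$ is clear. So assume $n\ge1$. The standing assumptions of Section 1 then hold for large $N$.

Suppose that $t\tau\le1$ and $r-c\ge a$. Deleting $a$ of the last $r-c$ equations enlarges $\mathcal P_F$ and reduces us to the case $a=0$. This is allowed because $1<j_0^2/4-\varepsilon/2$. In the remaining cases either $\tau>1/t$, or $c>N/2$ and so $\tau\ge1/(2K)$. We may therefore assume that part 2 of Lemma 2.1 applies.

Suppose that $t_0\le t$. By part 1 of Lemma 2.1, we have $P(t_0)\ge\theta$ for a constant $\theta>0$ independent of $N$. Choose constants $\delta\in(0,1)$ and $\gamma\in\mathbb Q_{>0}$ so small that

$$C_1\delta+C_1(t+3)\big(\exp(2\gamma)-1\big)<\theta.$$

Take a rational $u\in(t_0+\delta/2,\,t_0+\delta)$, and put $b=N\alpha/\gamma$. Then $\alpha/b=\gamma/N$, so the pair $(u,b)$ satisfies (1.4.3). Also $u\le d-2$ for large $N$.

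The three numbers $Nb=N^2\alpha/\gamma$, $d^+/d$ and $c/(N-c)$ are bounded. So $B(b)\le C_2$ for a constant $C_2$ independent of $N$. Fix a prime $p$ such that $\eta=2/(p-1)$ satisfies $2\eta C_2<\delta/2$.

We have $r\ge N/2$ and $d\ge\varepsilon N^2$, so Lemma 1.1 gives $(\mathrm H_\eta)$ for large $N$. Theorem A now yields

$$\delta/2<u-t_0\le2\eta C_2<\delta/2,$$

a contradiction. Hence $t_0>t$, and $(*)$ is proved.

Now take the degrees in the theorem. Write each $d_k>KN^2$ as a sum of integers in $[KN^2/2,\,KN^2]$. Let $F_k$ be a product of general forms of those degrees, and let the other $F_k$ be general.

At a point $(x,\ell)\in\mathcal P_F$ there are two possibilities for each $k$. Either two factors of $F_k$ vanish at $x$, or one factor vanishes at $x$ and its differential vanishes on $\ell$. So $\mathcal P_F$ is covered by finitely many general members of systems with the same value of $a$. Their degrees lie in $[\varepsilon N^2,KN^2]$.

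For each of these systems, $\tau$ exceeds its original value by at most $4/K\le\varepsilon/(2t)$. By $(*)$, the class $L_t$ is ample on each piece, hence on $\mathcal P_F$. Openness of ampleness completes the proof. ∎

**Theorem C.** *Fix $a\ge0$ and $\varepsilon\in(0,1)$, and let $N$ be large with $N+a$ even.*

1. *A general complete intersection in $\mathbb P^N$ of at least $(N+a)/2$ hypersurfaces, all of degree at least $(1+\varepsilon)\,2N^2/j_a^2$, has ample cotangent bundle.*
2. *No smooth complete intersection of $(N+a)/2$ hypersurfaces of a common degree $d\le(1-\varepsilon)\,2N^2/j_a^2$ has nef cotangent bundle.*

*In particular, the least uniform degree bound in Debarre's conjecture is asymptotic to $2N^2/j_0^2$ for even $N$, and to $2N^2/j_1^2$ for odd $N$.*

*Proof.* For part 1, apply Theorem B with $t=1$ to the first $(N+a)/2$ equations. Ampleness of the cotangent bundle passes to smooth subvarieties.

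Part 2 includes small degrees, which Theorem B does not cover. The case $d=1$ is trivial. So let $d\ge2$, and suppose that $L_1$ is nef on $\mathbb P(\Omega^1_X)$. This variety has dimension $2n-1$, and $L_0$ is nef on it as well.

By (1.1.1), for $1\le k\le2n$ the intersection number $L_1^{k-1}L_0^{2n-k}$ is a positive multiple of

$$g_k=\sum_j\binom kj(-1)^j\sigma_{a+j}.$$

Thus $g_k\ge0$, and also $g_0=\sigma_a>0$. For $u\in[0,1]$ it follows that

$$\sum_j\binom{2n}j(-u)^j\sigma_{a+j}=\sum_k\binom{2n}ku^k(1-u)^{2n-k}g_k\ge0.\tag{2.1.2}$$

Here $\sigma_l=\binom cl\alpha^l$. Fix $x$ slightly larger than $j_a^2/4$ with $\Phi_a(x)<0$. Since $2nc\sim N^2/2$, the bound on $d$ ensures that $u=x/(2nc\alpha)\le1$ for large $N$. For this $u$, the left side of (2.1.2) divided by $\sigma_a$ is independent of $d$ and tends to $\Phi_a(x)<0$. This is a contradiction. ∎

### 2.2 Fixed dimension

For $n\ge2$ put

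$$\Psi_n(u)=\sum_{j=0}^n\binom nj\binom{2n-1}j(-u)^j=(1+u)^nP_n^{(0,n-1)}\Big(\frac{1-u}{1+u}\Big),$$

where $P_n^{(0,n-1)}$ is a Jacobi polynomial. Thus $\Psi_n$ has $n$ simple positive zeros. Let $u_n$ be the smallest. The reciprocals of the zeros add up to $n(2n-1)$, so $u_n\le1/(2n-1)\le 1/3$. For surfaces, $u_2=1-\sqrt{2/3}$.

**Theorem D.** *Fix $n\ge2$ and $\varepsilon>0$. For large $d$, let $X\subset\mathbb P^{2n}$ be a general complete intersection of $n$ hypersurfaces of degree $d$. Then $\Omega^1_X(-t)$ is ample for every rational $t\le(u_n-\varepsilon)d$. On the other hand,*

$$H^0\big(X,S^m\Omega^1_X(-l)\big)=0\qquad\text{for all }m\ge1\text{ and }l\ge(u_n+\varepsilon)\,dm.$$

*Proof.* Here $a=0$ and $\sigma_l=\binom nl\alpha^l$. Formula (2.1.1) shows that, as $d\to\infty$, the polynomial $u\mapsto P(u/\alpha)$ converges coefficientwise to $\Psi_n$.

The quantity $Q(\rho)$ is a polynomial in $\alpha$ and $\rho$ whose coefficients depend only on $n$. It has no constant term, because $H^{N+1}=0$. Hence, for $b\ge1$,

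$$Q(0)\le C_3\alpha,\qquad Q(\alpha/b)-Q(0)\le C_3\alpha/b,$$

where $C_3$ depends only on $n$.

Suppose that $\alpha t_0\le u_n-\varepsilon'$ for some $\varepsilon'>0$ and arbitrarily large $d$. Then $P(t_0)$ is bounded below by a positive constant along these $d$. Choose a small constant $\gamma>0$ and a large constant $b$. Every rational $t$ with $\gamma d/2<t-t_0<\gamma d$ then satisfies (1.4.3) and $t\le d-2$.

Theorem A with $\eta=1$ gives $\gamma d/2\le2B(b)$. This is impossible, because $B(b)$ is bounded as $d\to\infty$. So $\liminf\alpha t_0\ge u_n$, which proves the ampleness.

Since $u_n$ is a simple zero, we can choose a rational $u<u_n$ such that $\Psi_n'(u)<0$ and

$$(2n-1)\Psi_n(u)+\varepsilon\Psi_n'(u)<0.$$

Put $t_1=u/\alpha$. For large $d$, the class $L_{t_1}$ is ample on $\mathbb P(\Omega^1_X)$. For every $t\ge(u_n+\varepsilon)d$ we then have

$$\frac{L_t\cdot L_{t_1}^{2n-2}}{(2n-2)!}=\Lambda\big((2n-1)P(t_1)+(t-t_1)P'(t_1)\big)<0.$$

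So no positive multiple of $L_t$ is effective. A nonzero section of $S^m\Omega^1_X(-l)$ would make $mL_{1+l/m}$ effective. ∎

Theorem D shows a direct passage from ampleness to the absence of all sections. Our estimates do not give the same passage in the setting of Theorem C.

**Question.** Let $X\subset\mathbb P^{2n}$ be a very general complete intersection of $n$ hypersurfaces of degree $d\le(1-\varepsilon)\,8n^2/j_0^2$, with $n$ large. Is $H^0(X,S^m\Omega^1_X)=0$ for all $m\ge1$?
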